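\documentclass[twoside,12pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb,mathptmx}

\theoremstyle{plain}
\newtheorem{Theorem}{\sc Theorem}[section]
\newtheorem{Proposition}[Theorem]{\sc Proposition}
\newtheorem{Corollary}[Theorem]{\sc Corollary}
\newtheorem{Lemma}[Theorem]{\sc Lemma}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\cO}{{\mathcal O}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\hD}{\widehat{\Delta}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\HN}{\operatorname{HN}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{{\large The sharp discriminant bound in the restriction theorem\\ for semistable sheaves}}
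\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

We determine the smallest discriminant of a semistable sheaf that becomes unstable on a general hypersurface of a given large degree.

\begin{Theorem}\label{main}
Let $H$ be a very ample divisor on a smooth projective variety $X$ of dimension $n\ge2$ over an algebraically closed field of characteristic $0$. There is a number $a_0$, depending only on $n$ and $H^n$, with the following property. If $a\ge a_0$ and $E$ is an $H$-semistable torsion free sheaf of any rank with
$$\Delta(E)H^{n-2}\le(2a-1)\binom{a+n-1}{n-1},$$
then the restriction of $E$ to a general divisor in $|aH|$ is semistable.
\end{Theorem}

The right hand side cannot be increased by $1$, for any $n$ and any $a$ (Example \ref{example}).

Langer \cite[Theorem 0.1]{La2} obtained the same conclusion for a sheaf of rank $r$ under the assumption
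$$\binom{a+n}{n}>\frac12\left(\max\left\{\frac{r^2-1}{4},1\right\}H^n+1\right)\Delta(E)H^{n-2}+1 .$$
For $a\ge2$ this assumption implies ours. Theorem \ref{main} removes the factor of order $r^2H^n$ and gives the exact constant. To our knowledge, the best earlier bound not involving the rank was the linear one, $a>\frac12\Delta(E)H^{n-2}$, of \cite[Theorem 2.5]{La2}. Flenner's theorem \cite{Fl} does not involve the discriminant, so it is stronger when the rank is small. The theorems of Bogomolov \cite{Bo}, Langer \cite{La1} and Feyzbakhsh \cite{Fe} apply also to special divisors, but for a fixed rank their bounds grow at least as the square root of the discriminant.

We also prove two explicit bounds. It suffices to take $a\ge2n(\Delta(E)H^{n-2})^{1/n}$ (Theorem \ref{final}). If $aH^n\ge4$, it also suffices that $\Delta(E)H^{n-2}\le(2a-1)r$, and this is again sharp (Theorem \ref{perrank}). In characteristic $p$ one adds to the discriminant the same correction term as in \cite[Theorem 2.1]{La2}. Then the second bound holds for all $p$, and the first holds if $p\ge r$ or $n=2$.

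Two points are left open. We do not compute $a_0$, and we do not know whether one can take $a_0=1$. In characteristic $p$ we obtain the exact bound of Theorem \ref{main} only for sheaves of rank at least $c_na^{n-2}$, where $c_n$ depends only on $n$.

In the proof we show that a sheaf with unstable restriction has both a large discriminant per unit of rank and a large rank. The first estimate uses the elementary transformations of Bogomolov and Langer. Related estimates, with a different use of integrality, appear in \cite{Fe} and \cite[Section 2]{DS}. If $\Delta(E)H^{n-2}/r$ is small compared with $a^2$, we bound the rank by testing a destabilizing subsheaf at finitely many generic points. This rests on a combinatorial form of Maruyama's induction on the rank \cite{Ma}; compare also the use of general polygons in \cite{BK}. In the remaining case we degenerate the hypersurface to a cone over a curve and bound the rank using representations of a Heisenberg group.

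Section 1 fixes the setting and states the results that we quote. Section 2 treats the discriminant per unit of rank. Sections 3 and 4 contain the two lower bounds on the rank. Section 5 combines them and gives the example.

\subsection{Notation and conventions}

Throughout, $X$ is a smooth projective variety of dimension $n\ge2$ over an algebraically closed field $k$ of characteristic $p\ge0$, $H$ is very ample and $d=H^n$. Unless stated otherwise, semistable means slope semistable with respect to $H$. For a sheaf of rank $r$ we put $\Delta=2rc_2-(r-1)c_1^2$. We write $S_a$ for the space of forms of degree $a$ on $\PP^n$, and
$$N(a)=\binom{a+n}{n},\qquad h(a)=\binom{a+n-1}{n-1}=N(a)-N(a-1).$$
For $a\ge1$ we have $a^{n-1}/(n-1)!\le h(a)\le na^{n-1}$. We use freely that Harder--Narasimhan filtrations commute with field extensions.

\section{Preliminaries}

Let $E$ be a semistable torsion free sheaf of rank $r\ge2$ on $X$. If $p>0$ and $\mu_{\max}(\Omega_X)>0$, let $L_X=\lim_s\mu_{\max}((\mathrm{Fr}^s)^*\Omega_X)/p^{s+1}$, where $\mathrm{Fr}$ is the Frobenius morphism. Otherwise let $L_X=0$. We set
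$$\hD=\hD(E)=\Delta(E)H^{n-2}+\frac{r^2(r-1)^2L_X^2}{4d}.$$

\begin{Theorem}\label{bog} {\rm(Bogomolov, Langer; see \cite[Theorem 1.1]{La2})}
Every semistable torsion free sheaf $G$ on $X$ satisfies $\hD(G)\ge0$.
\end{Theorem}

For a coherent sheaf $B$ on $X$ we define two additive invariants:
$$\delta(B)=c_1(B)H^{n-1}-\mu(E)\rk B,\qquad q(B)=-2\left[\mathrm{ch}(B)\exp(-c_1(E)/r)\right]_2H^{n-2}.$$
Thus $q(E)=\Delta(E)H^{n-2}/r$, and $\delta\le0$ on subsheaves of $E$.

\begin{Lemma}\label{basic}
Let $E(-bH)\subset G\subset E$, and let the Harder--Narasimhan factors of $G$ have ranks $r_i$ and slopes $\mu(E)-\lambda_i$. Then $0\le\lambda_i\le bd$ and
$$\hD/r\ge q(E/G)-\frac1d\sum r_i\lambda_i^2.$$
\end{Lemma}

\begin{proof}
The bounds on $\lambda_i$ follow from the semistability of $E$ and $E(-bH)$. By Theorem \ref{bog} and the Hodge index theorem, the value of $q$ on the $i$-th factor is at least $-r_i(r-1)^2L_X^2/4d-r_i\lambda_i^2/d$. Now sum over $i$.
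\end{proof}

Following Flenner, we use divisors pulled back from projective space. Let $\pi:X\to\PP^n$ be a general linear projection. Let $f\in S_a\otimes K$ be the generic form, where $K$ is the function field of $S_a$. Put $\bar D=\{f=0\}\subset\PP^n_K$ and $D=\pi^{-1}(\bar D)$. By Kleiman's transversality theorem, the locus where $d\pi$ has rank at most $j$ has dimension at most $j$, so $D$ is smooth. Let
$$\cK_a=\ker(S_a\otimes\cO_{\PP^n}\to\cO_{\PP^n}(a)).$$
Then $D$ is the generic fibre of the map from the total space of $\pi^*\cK_a$ to $S_a$. Hence $\Pic X\to\Pic D$ is surjective, and \emph{the degree of every sheaf on $D$ defined over $K$ is divisible by $a$}. In the same way $\Pic\bar D=\ZZ\cdot\cO(1)$, so every effective divisor on $\bar D$ is cut out by a form over $K$.

Since semistability is open, it is always enough to show that $E_D$ is semistable. Passing to the reflexive hull does not affect this question and does not increase $\hD$. So from now on we assume that $E$ is reflexive.

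For a saturated subsheaf $A\subset E$ let $\fa(A)$ be the ideal of maximal minors of $\pi_*A\to\pi_*E$. It is defined where $\pi_*E$ is locally free, so outside codimension $3$ in $\PP^n$. Its zero set has codimension at least $2$.

\begin{Lemma}\label{derivative}
If $E_D$ is not semistable, then it has Harder--Narasimhan factors $F$ and $Q$ with $\mu(F)>\mu(Q)$ and a non-zero map $F\otimes\pi^*\cK_a\to Q$ over $K$. If $p>0$, then $\cK_a$ has to be replaced here by $(\mathrm{Fr}^s)^*\cK_a$ for some $s\ge0$.
\end{Lemma}

\begin{proof}
This is the usual descent argument; see \cite[proof of Theorem 3.1.2]{HL} and \cite[proof of Theorem 2.1, Step 1]{La2}. The filtration extends to the total space of $\pi^*\cK_a$. It is not pulled back from $X$, because $E$ is semistable. If $p>0$ we first descend it along the relative Frobenius morphism over $X$ as many times as possible. Then its second fundamental form along the fibres over $X$ is non-zero, and this gives the required map.
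\end{proof}

We will use three more known results.

\begin{Theorem}\label{tensor}
Let $F$ and $Q$ be semistable sheaves on a normal projective variety, with $\mu(F)>\mu(Q)$. If $p=0$ or $p>\rk F+\rk Q-2$, then all non-zero subsheaves of ${\mathcal Hom}(F,Q)$ have negative degree.
\end{Theorem}

For $p=0$ see \cite[Theorem 3.1.4]{HL}. For $p>0$ one restricts to a general complete intersection curve of high degree \cite[Section 3.3]{La3} and applies the tensor product theorem of \cite{IMP}.

\begin{Theorem}\label{flenner} {\rm(\cite{Fl})}
If $p=0$ and $(N(a)-a-1)/a>d\max\{(r^2-1)/4,1\}$, then the restriction of $E$ to a general divisor in $|aH|$ is semistable.
\end{Theorem}

\begin{Theorem}\label{FL} {\rm(\cite[Theorem 5.5]{FL})}
Let $G$ be a semistable bundle of rank $\rho$ and slope $a\lambda$ on a smooth plane curve of degree $a\ge5$ in characteristic $0$, where $0\le\lambda\le(a-3)/2$. Then $h^0(G)\le\rho(\lambda+1)(\lambda+2)/2$ if $\lambda\ge1$, and $h^0(G)\le3\rho$ if $\lambda<1$.
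\end{Theorem}

With $\lambda'=a-3-\lambda$ we have $\chi(G)=\rho(\lambda(\lambda+3)-\lambda'(\lambda'+3))/2$. So Theorem \ref{FL} and Serre duality give
\begin{equation}\label{h0}
h^0(G)\le\rho\left(3+\lambda(\lambda+3)/2\right)\qquad\text{for all }\lambda\ge0.
\end{equation}

\section{Restriction theorem in terms of $\Delta/r$}

\begin{Theorem}\label{perrank}
If $ad\ge4$ and $\hD(E)\le(2a-1)r$, then the restriction of $E$ to a general divisor in $|aH|$ is semistable.
\end{Theorem}

For $ad\ge4$ both $a^2d/2$ and $4a-8/d$ are at least $2a$. So the theorem follows from the next proposition.

\begin{Proposition}\label{extend}
Assume that $E_D$ is not semistable and $\hD/r\le a^2d/2$. Then there are a saturated subsheaf $A\subset E_K$ and a non-zero form $g$ over $K$ of degree $e>-\delta(A)$ such that $\fa(A)|_{\bar D}$ vanishes on the divisor $\{g=0\}$. Moreover, $\hD/r\ge ae$ and
$$\hD/r\ge2a-1+1/r\quad\text{if }e=1,\qquad \hD/r\ge4a-8/d\quad\text{if }e\ge2.$$
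\end{Proposition}

\begin{proof}
Let $F\subset E_D$ be the maximal destabilizing subsheaf, $\rho$ its rank and $l=r-\rho$. The number $\varepsilon=\deg F/a-\rho\mu(E)$ is positive and lies in $\frac1r\ZZ$.

\medskip
\emph{Step 1.} We extend $F$ to $X$.

Let $G$ be the kernel of $E\to E_D/F$. By Grothendieck--Riemann--Roch, $q(E/G)=2a\varepsilon+la^2d$. In the notation of Lemma \ref{basic} we have $\sum r_i\lambda_i=lad$, so
\begin{equation}\label{star}
\hD/r\ge2a\varepsilon+\frac1d\sum r_i\lambda_i(ad-\lambda_i).
\end{equation}
Let $A\subset G$ be the step of the filtration made of the factors with $\lambda_i<ad/2$. Put
$$u=\sum_{\lambda_i<ad/2}r_i\lambda_i=-\delta(A),\qquad u'=\sum_{\lambda_i\ge ad/2}r_i(ad-\lambda_i).$$
Then $u-u'=(\rk A-\rho)ad$, and (\ref{star}) gives $\hD/r\ge2a\varepsilon+a(u+u')/2$. Hence $u+u'<ad$. It follows that $\rk A=\rho$ and $u=u'<ad/2$.

The sheaf $A$ is saturated in $E$ away from $D$. It is also saturated at the generic point of $D$, since otherwise its saturation would have $\delta\ge ad-u>0$. So we can replace $A$ by its saturation without changing its degree, and $A_D$ coincides with $F$ at the generic point of $D$. Thus $\fa(A)|_{\bar D}$ vanishes on a divisor of degree $\deg F-\deg A_D=ae$, where $e=\varepsilon+u$. This divisor is defined over $K$. Hence $e$ is an integer and the divisor is cut out by a form of degree $e$. Finally, $\hD/r\ge2a\varepsilon+au\ge ae$.

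\medskip
\emph{Step 2.} We prove the two finer inequalities.

Let $\lambda=\lambda_i$ be the largest $\lambda_i$ occurring in $u$, and let $\lambda'=ad-\lambda_j$ be the largest $ad-\lambda_j$ occurring in $u'$. Then $r_i\lambda\le u$ and $r_j\lambda'\le u$, and (\ref{star}) gives
$$\hD/r\ge2ae-u(\lambda+\lambda')/d\ge2ae-2u^2/d .$$
Let $e\ge2$. If $u\le2$, the right hand side is at least $4a-8/d$. If $u>2$, the same holds because $e>u$ and $2au-2u^2/d$ increases on $[0,ad/2]$.

Let $e=1$, so that $u\le1-1/r$. It suffices to show that $\lambda+\lambda'\le1$. This is clear if $r_i,r_j\ge2$. If $r_i=1$, then $\mu(E)-\lambda\in\ZZ$ and $\mu(E)+\lambda'\in\frac1{r_j}\ZZ$. So $\lambda+\lambda'$ lies in $\frac1{r_j}\ZZ$ and is smaller than $1+1/r_j$, hence it is at most $1$. The case $r_j=1$ is symmetric.
\end{proof}

\section{Lower bound on the rank for small $\Delta/r$}

\begin{Theorem}\label{tame}
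Assume that $E_D$ is not semistable and $\hD/r\le a^2/5$. If $e$ is as in Proposition \ref{extend}, then
$$r>h(a-e+1)-(n+1)e^{n-1}.$$
\end{Theorem}

We begin with a formal lemma. Fix an algebraically closed field $\LL\supset K$ of uncountable transcendence degree. Let $\cL$ be the lattice of saturated subsheaves of $E_{\LL}$, and write $A\vee B$ for the saturation of $A+B$. A \emph{degree function} is a function $\varphi$ on $\cL$ which is bounded above, takes values in a discrete subgroup of ${\mathbb Q}$, vanishes on $0$ and $E$, and satisfies
$$\varphi(A\vee B)+\varphi(A\cap B)\ge\varphi(A)+\varphi(B).$$
As usual, it defines semistability and a unique Harder--Narasimhan filtration for every interval of $\cL$.

Let $\varphi_1,\varphi_2,\dots$ be functions on $\cL$. For a finite set $J$ let $\varphi_J$ be the average of the $\varphi_j$, $j\in J$. We call the sequence \emph{$m$-symmetric} if $\varphi_J$ is a degree function whenever $|J|\ge m$, and every permutation of finitely many $\varphi_i$ is induced by an automorphism of $\cL$. Let $\HN_J$ denote the Harder--Narasimhan filtration of $E$ for $\varphi_J$.

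\begin{Lemma}\label{helly}
If the sequence is $m$-symmetric and all factors of $\HN_J$ have rank at most $|J|-m$, then $\HN_{J-\{i\}}=\HN_J$ for all $i\in J$.
\end{Lemma}

\begin{proof}
Let $\Gamma_J$ be the group of automorphisms of $\cL$ that permute the $\varphi_j$, $j\in J$, and fix the other $\varphi_j$. On a $\Gamma_J$-invariant element of $\cL$ all $\varphi_j$, $j\in J$, take the same value. This applies to the steps of $\HN_J$. So it suffices to prove the following claim: a $\Gamma_J$-invariant $\varphi_J$-semistable interval of rank $\rho\le|J|-m$ is $\varphi_{J-\{i\}}$-semistable.

We use induction on $\rho$, the case $\rho=1$ being trivial. Let ${\mathcal F}^i$ be the Harder--Narasimhan filtration of the interval for $\varphi_{J-\{i\}}$. Suppose that it is non-trivial for one $i$, hence for all $i\in J$. It is $\Gamma_{J-\{i\}}$-invariant and its factors have rank at most $\rho-1$. By induction they are $\varphi_{J-\{i,j\}}$-semistable for $j\ne i$, and their slopes are unchanged. So ${\mathcal F}^i$ is the Harder--Narasimhan filtration for $\varphi_{J-\{i,j\}}$, and the same holds for ${\mathcal F}^j$. Thus all ${\mathcal F}^i$ coincide. Since $\varphi_J$ is the average of the $\varphi_{J-\{i\}}$, this filtration destabilizes the interval for $\varphi_J$, a contradiction.
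\end{proof}

\begin{Corollary}\label{bigfactor}
Let the sequence be $m$-symmetric, and assume that for every $A\in\cL$ we have $\varphi_i(A)\le0$ for all but finitely many $i$. If $|J|\ge m$ and $\varphi_J$ takes a positive value, then $\HN_J$ has a factor of rank at least $|J|-m+1$. In particular, $r\ge|J|-m+2$.
\end{Corollary}

\begin{proof}
Otherwise Lemma \ref{helly} applies to $J$, and by symmetry to all sets of the same size. So $\HN_J$ does not change when we exchange the elements of $J$ for others, one at a time. Its first step $A$ then has $\varphi_{J'}(A)>0$ whenever $|J'|=|J|$, contrary to the assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tame}]
We have $1\le e\le a/5$. Unless stated otherwise, irreducible components are taken over $\bar K$.

\medskip
\emph{Step 1.} We construct degree functions from valuations.

Let $v$ be a divisorial valuation on $\PP^n_{\LL}$ whose centre meets the locus where $\pi_*E$ is locally free. Put $v(A)=v(\fa(A))$. We claim that for finitely many such $v_j$ and rational $c_j\ge0$, the function $\delta+\sum c_jv_j$ is a degree function provided that
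\begin{equation}\label{movable}
\sum c_jv_j(\Theta)\le\deg\Theta\qquad\text{for every effective divisor }\Theta\subset\PP^n_{\LL}.
\end{equation}
Given $A,B\in\cL$, let $\Theta$ be the divisor of the torsion of $\pi_*E/(\pi_*A+\pi_*B)$. Comparing determinants on $\PP^n$ and over the valuation ring of $v$, we get
\begin{align*}
\delta(A\vee B)+\delta(A\cap B)-\delta(A)-\delta(B)&=\deg\Theta,\\
v(A\vee B)+v(A\cap B)-v(A)-v(B)&\ge-v(\Theta).
\end{align*}
This gives the required inequality. For boundedness, embed the reflexive exterior powers of $\pi_*E$ into sums of line bundles. A non-zero component of the map from $\det\pi_*A$ gives a divisor $\Theta$ with $v_j(\Theta)\ge v_j(A)$ and $\deg\Theta\le\mathrm{const}-\delta(A)$.

\medskip
\emph{Step 2.} We show that $\{g=0\}_{\rm red}\cap\bar D$ is reduced.

Each prime divisor of $\bar D$ over $K$ is cut out by a form, and $g$ is a product of such forms. Distinct prime divisors have no common component, and the components of each are Galois conjugate. So we need only exclude that a reduced hypersurface of degree at most $e$ meets $\bar D$ with multiplicity at least $2$ along every component of the intersection.

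Cutting with a general plane defined over $k$, we may assume that $n=2$. Let $P$ be a component of our curve, of degree $w$. Then $P\cap\bar D$ consists of at most $aw/2+w(e-w)$ points. These points determine $f|_P$ up to a scalar and finitely many choices. As the coefficients of $f$ are algebraically independent,
$$N(a)\le(N(w)-1)+aw/2+w(e-w)+1+N(a-w).$$
But $N(a)-N(a-w)-N(w)=aw-w^2-1$. So $a\le2e+2$, which is false.

\medskip
\emph{Step 3.} We define a symmetric sequence.

Let $Y=\sum s_PP$ be a Galois invariant divisor with $0\le Y\le\{g=0\}$. Let $g_P$ be an equation of $P$. At the generic point of a component $Z$ of $P\cap\bar D$, the forms $g_P$ and $f$ are regular parameters. Let $v_Z$ be the monomial valuation with $v_Z(g_P)=1$ and $v_Z(f)=s_P$, and put
$$\varphi_Y=\delta+\sum_Z\frac{\deg Z}{a}\,v_Z .$$
For $Y=\{g=0\}$ the sheaf $A$ of Proposition \ref{extend} has $\varphi_Y(A)\ge\delta(A)+e>0$. Choose a minimal $Y$ for which $\varphi_Y$ takes a positive value on $\cL$. Then $Y\ne0$. The bound in the theorem decreases with $e$, so we may assume that $e=\deg Y$.

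Let $w$ be the largest degree of a component of $Y$. Write $Y=Y'+sY_1$, where $Y_1$ is a Galois orbit of components of degree $w$ and $Y'$ has no component in common with $Y_1$. By minimality, $\varphi_{Y'}\le0$.

Let $\Xi$ be the irreducible variety of tuples $\xi=(\xi_P)$, indexed by the components $P$ of $Y_1$. Here $\xi_P\subset\PP^n$ is a curvilinear scheme of length $s$, supported at a smooth point $y_P$ of $P$ and transversal to $P$. There are local coordinates $g_P,z_1,\dots,z_{n-1}$ in which $\xi_P$ has the ideal $(g_P^s,z_1,\dots,z_{n-1})$. Let $v_{\xi_P}$ be the monomial valuation with weights $(1,s,\dots,s)$. It does not depend on the choice of the $z_j$.

Let $g'$ be an equation of $Y'$. Let $k_0\subset\bar K$ be the algebraic closure of the field generated over $k$ by the coordinates of $Y$ and of $f\bmod g'$. Both $\varphi_{Y'}$ and $\Xi$ are defined over $k_0$. For independent generic points $\xi_1,\xi_2,\dots$ of $\Xi$ over $k_0$ we put
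$$\varphi_i=\varphi_{Y'}+w\sum_{P\subset Y_1}v_{\xi_{i,P}} .$$
These functions are permuted by automorphisms of $\LL$ over $k_0$. For a fixed $A$ and almost all $i$, the points $y_{i,P}$ avoid the zeros of $\fa(A)$, so that $\varphi_i(A)=\varphi_{Y'}(A)\le0$.

We claim that the sequence is $m$-symmetric for $m=we^{n-1}$. An average of degree functions is a degree function, so we may assume that $|J|=m$. We check (\ref{movable}) for a prime divisor $\Theta$. If $\Theta$ is a component of $Y$, it is an equality. Otherwise
$$v_Z(\Theta)\le s_P\ord_Z(\Theta|_P),\qquad v_{\xi_P}(\Theta)\le s\,\mathrm{mult}_{y_P}(\Theta|_P).$$
By the first inequality, $Y'$ contributes at most $\deg Y'\deg\Theta/a$. For $P\subset Y_1$ we have
$$\sum_{i\in J}\mathrm{mult}_{y_{i,P}}(\Theta|_P)\le we^{n-2}\deg\Theta .$$
Indeed, this is B\'ezout's theorem if the $m$ points are cut out on $P$ by $n-1$ general forms of degree $e$. By semicontinuity it holds for generic points. So $Y_1$ contributes at most $s\deg Y_1\deg\Theta/e$. The two contributions add up to at most $\deg\Theta$, which proves the claim.

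The same check shows that $\varphi_Y$ is a degree function. From now on let $A$ be the first step of its Harder--Narasimhan filtration. It is invariant under the automorphisms of $\LL$ over $K$. Hence $v_Z(A)$ is the same for all components $Z$ of $Y_1\cap\bar D$.

Suppose that $\xi_P\subset\bar D$ and that $y_P\in Z$ is a smooth point of $P\cap\bar D$. Then $v_{\xi_P}(f)\ge s$, so $v_{\xi_P}(A)\ge v_Z(A)$. If this holds for all members of the tuple $\xi_i$, then $\varphi_i(A)\ge\varphi_Y(A)>0$.

\medskip
\emph{Step 4.} We show that many of the $\xi_i$ can be chosen in this way.

Let $c$ be the transcendence degree over $k$ of the field of definition of $Y$. Then
$$c\le\sum_P(N(\deg P)-1)\le e\,h(w)\le nwe^{n-1}.$$
Put $t=w\,h(a-e+1)-1-c$. Over $k_0$, the form $f$ is the generic point of a subvariety ${\mathcal V}$ of codimension at most $c$ in the affine space $f+g'S_{a-\deg g'}$. Write its tangent space at $f$ as $g'V$, where $V\subset S_{a-\deg g'}$. We first find $\xi_1,\dots,\xi_t\in\Xi$ which lie in $\bar D$, are supported at smooth points of $Y_{\rm red}\cap\bar D$, and make the restriction map
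\begin{equation}\label{onto}
V\to\bigoplus_{i,P}\cO_{\xi_{i,P}}
\end{equation}
surjective.

Write the equation of $sY_1$ as a product $g_1g_2\cdots$ of irreducible forms, and filter both sides of (\ref{onto}) by divisibility by $g_1\cdots g_{j-1}$. The $j$-th graded piece of $V$ is a subspace $V_j\subset S_{b_j}/(g_j)$, where $b_j\ge b:=a-e+w$. The codimensions of the $V_j$ add up to at most $c$. The $j$-th graded map is the evaluation at the $t$ points on $\{g_j=0\}$.

Fix $P$ and a general linear form $\ell$. Consider the forms $u\in S_b$ such that $\ell^{b_j-b}u\in V_j$ for all $j$ with $g_j=g_P$. They form a subspace of codimension at most $c$. Its restriction to the reduced scheme $P\cap\bar D$ has dimension at least $N(b)-N(b-w)-1-c\ge t$. So any dense open subset of $P\cap\bar D$ contains $t$ points imposing independent conditions on this subspace. For such points all the graded maps are surjective, and so is (\ref{onto}).

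Hence the incidence scheme in ${\mathcal V}\times\Xi^t$ is smooth over $\Xi^t$ at $(f,\xi_1,\dots,\xi_t)$. Replace $(\xi_i)$ by the generic point of a component of the fibre over $f$ passing through it. By a dimension count we obtain a generic point of the incidence scheme, at which it is smooth over $\Xi^t$. So the new $\xi_1,\dots,\xi_t$ are independent generic points of $\Xi$ over $k_0$.

By Step 3, $\varphi_i(A)>0$ for $i\le t$. If $t\ge m$, Corollary \ref{bigfactor} gives
\begin{equation}\label{rank}
r\ge t-m+2=w\,h(a-e+1)-c-we^{n-1}+1 .
\end{equation}
This inequality is trivial if $t<m$. Together with the bound on $c$ it proves the theorem.
\end{proof}

For $e=1$ the theorem gives $r\ge h(a)-n$. We need the exact value.

\begin{Proposition}\label{exact}
Let $a$ be large in terms of $n$ and $d$. If $E_D$ is not semistable and $\hD/r\le3a$, then $r\ge h(a)$.
\end{Proposition}

\begin{proof}
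We keep the notation of the previous proof. By Proposition \ref{extend} we have $e=1$. So $Y$ is a hyperplane, $m=1$, $c\le n$ and $\varphi_i=\delta+\ord_{y_i}$ with $y_i\in Y$. Suppose that $r<h(a)$. Then $c>0$ by (\ref{rank}), so $Y$ is not defined over $k$. Put $t_0=h(a)-1-n\le t$.

\medskip
\emph{Step 1.} We find $A'\in\cL$ of rank or corank at most $n$, and an integer $j>-\delta(A')$, such that $\fa(A')|_Y$ vanishes on a divisor of degree at least $j(a-2)$.

If $n=2$, then $t_0=a-2$. By Corollary \ref{bigfactor}, the non-trivial filtration $\HN_{\{1,\dots,t_0\}}$ has a factor of rank at least $t_0\ge r-n$. Take for $A'$ a proper non-zero step adjacent to this factor, and $j=\ord_{y_i}(A')$, which is the same for all $i\le t_0$.

Let $n\ge3$. The form $f|_Y$ has transcendence degree at least $h(a)-n$ over $k_0$, whereas reducible forms depend on at most $h(a-1)+n-1$ parameters. So $Z=Y\cap\bar D$ is irreducible. Now let $y_1,y_2,\dots$ be independent generic points of $Z$ over $\bar K$. The functions $\delta+\ord_{y_i}$ form a $1$-symmetric sequence, and they are positive on $A$. By Lemma \ref{helly}, all sets $J$ with $|J|>r$ give the same non-trivial filtration.

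This filtration has a factor of rank at least $t_0$. Otherwise it would equal $\HN_{\{1,\dots,t_0\}}$ by Lemma \ref{helly}. That contradicts Corollary \ref{bigfactor}, since by Step 4 above $y_1,\dots,y_{t_0}$ are independent generic points of $Y$ over $k_0$. Choose $A'$ and $j$ as before. Then $\fa(A')$ vanishes to order $j$ at all $y_i$, hence along $Z$.

\medskip
\emph{Step 2.} We make elementary transformations along two hyperplane sections.

Let $H_1=\pi^{-1}(Y)$ and $l=\rk E/A'$. Let $Q_1$ be the quotient of $(E/A')|_{H_1}$ by its maximal subsheaf of dimension at most $n-2$. By Step 1 this subsheaf has degree at least $j(a-2)$ in dimension $n-2$. Hence
$$q(Q_1)\ge2\delta(A')+ld+2j(a-2)\ge ld+2(a-3).$$
An automorphism of $\LL$ over $k$ that moves $Y$ turns $Q_1$ into a quotient $Q_2$ supported on another hyperplane section $H_2$. Consider the exact sequence
$$0\to G\to E\to Q_1\oplus Q_2\to R\to0 .$$
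The sheaf $R$ is supported on $H_1\cap H_2$. At the generic point of $\pi(H_1\cap H_2)$ the fibres of $\pi_*Q_i$ have dimension $dl$, and that of $\pi_*E$ has dimension $dr$. So $-q(R)\ge2d\max\{0,2l-r\}$. In Lemma \ref{basic} we now have $b=2$ and $\sum r_i\lambda_i=2ld$, so $\frac1d\sum r_i\lambda_i^2\le4ld$. Therefore
$$\hD/r\ge4(a-3)-2d\min\{l,r-l\}\ge4a-12-2dn .$$
For large $a$ this contradicts $\hD/r\le3a$.
\end{proof}

\section{Lower bound on the rank for arbitrary $\Delta/r$}

In this section $n\ge3$ and $\nu=n-2$.

\begin{Theorem}\label{wild}
Assume that $E_D$ is not semistable.
\begin{enumerate}
\item If $p=0$ or $p\ge r$, then $r>(a/2\nu)^{\nu}$.
\item If $p=0$, then $r>ca^{\nu}$ for every constant $c$, once $a$ is large in terms of $n$, $d$ and $c$.
\end{enumerate}
\end{Theorem}

The second part needs some linear algebra, which we do first. Let $\Lambda$ be a two-dimensional vector space over an algebraically closed field $\kappa$ of characteristic $0$. By a \emph{module} we mean a finite-dimensional $\ZZ^\nu$-graded vector space $M$ with two families of operators. The operators $T_i(z)$, $1\le i\le\nu$, are linear in $z\in\Lambda$, commute with each other, and are homogeneous of degree $e_i$, the $i$-th basis vector. The operators $R_2,\dots,R_\nu$ commute with each other and satisfy
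$$[T_i(z),R_i]=T_1(z),\qquad[T_j(z),R_i]=0\quad(j\ne i).$$
For $P\in\Sym\Lambda$ we write $P(T_i)$ for the corresponding element of the polynomial ring $\kappa[T_1,\dots,T_\nu]$ in $2\nu$ variables. Let $\fm\subset\kappa[T_1]$ be the ideal generated by the $T_1(z)$. Let $\fb_P$ be the ideal generated by $P(T_1)$ and by the coefficients of the polynomials $P(T_i+\tau T_1)$ in $\tau$, for $i\ge2$.

\begin{Lemma}\label{relations}
Let $c$, $b$ and $L$ be positive integers, with $L$ large in terms of $c$, $b$ and $\nu$. Let $M$ be a module with $\dim M\le cL^\nu$.
\begin{enumerate}
\item There is a non-zero form $P$ of degree at most $2\nu c^2$ with $\fb_P\fm^{6\nu L}M=0$.
\item Fix $z\in\Lambda$, put $t_i=T_i(z)$, and let $M^{(b)}=\bigcap_{i\ge2}\ker t_i^b$. Then the number of Jordan blocks of $t_1$ on $M^{(b)}$ of size greater than $L$ is bounded in terms of $c$, $b$ and $\nu$.
\end{enumerate}
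\end{Lemma}

\begin{proof}
(1) Fix $z\in\Lambda$ and put $t_i=T_i(z)$ and $\sigma=(t_1\cdots t_\nu)^L$. The restriction of $\sigma$ to $M_\alpha$ factors through $M_{\alpha+s}$ for every $s\in[0,L)^\nu$. Hence the sum of $\dim\sigma M_\alpha$ over any coset of $(L\ZZ)^\nu$ is at most $c$. If $v\in\sigma M_\alpha$ and $P\in\Sym^c\Lambda$, then $P(T_i)v\in\sigma M_{\alpha+ce_i}$. So $P(T_i)v=0$ for some non-zero $P\in\Sym^c\Lambda$.

Take the product of these forms over all $i$ and over bases of the spaces $\sigma M_\alpha$, $\alpha\in(L\ZZ)^\nu$. Every degree is moved into $(L\ZZ)^\nu$ by a monomial dividing $\sigma$. So we get a form $P$ of degree at most $\nu c^2$ with $P(T_i)\sigma^2M=0$ for all $i$. We do this for both members $z$ of a basis of $\Lambda$, and from now on $P$ is the product of the two forms.

For $i\ge2$ let $\partial_i$ be the derivation sending $T_i$ to $T_1$ and the other $T_j$ to $0$. The annihilator ${\mathfrak n}$ of $M$ is stable under $\partial_i$, because of $R_i$. Applying $t_i\partial_i$ repeatedly we get $t_i^j\,\partial_i^j(P(T_i))\,\sigma^2\in{\mathfrak n}$ for all $j$. So ${\mathfrak n}:\fb_P$ contains $(t_1\cdots t_\nu)^{3L}$. This ideal is stable under the $\partial_i$, so it contains $t_1^{3\nu L}$. This holds for both $z$, and (1) follows.

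(2) We start with the standard argument for the Heisenberg algebra. Let $v_1,\dots,v_\beta\in M^{(1)}$ generate independent Jordan blocks of $t_1$ of size greater than $L'$. Then the vectors
$$R_2^{s_2}\cdots R_\nu^{s_\nu}t_1^{s_1}v_j,\qquad s_1+\dots+s_\nu\le L',$$
are linearly independent. To see this, apply to a linear relation the operator $t_2^{s_2}\cdots t_\nu^{s_\nu}$ for a term with $s_2+\dots+s_\nu$ maximal. So $\beta\le\nu!\dim M/L'^\nu$.

Monomials in $t_2,\dots,t_\nu$ give a filtration of the $\kappa[t_1]$-module $M^{(b)}$ with $b^{\nu-1}$ factors, each embedded in $M^{(1)}$. The number of blocks of size greater than $L'$ in a module is the minimal number of generators of the image of $t_1^{L'}$. So in an extension, the number of blocks of size greater than $L'+L''$ is at most the number of blocks of size greater than $L'$ in the submodule plus the number of blocks of size greater than $L''$ in the quotient. Now take $L'=\lfloor L/b^{\nu-1}\rfloor$.
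\end{proof}

For a second module $M'$ we mark the operators and ideals with a prime.

\begin{Lemma}\label{socle}
Let $c,\theta>0$ and let $m$ be large in terms of $c$, $\theta$ and $\nu$. Let $M$ and $M'$ be modules with $\dim M+\dim M'\le cm^\nu$. Assume that $\psi\in M\otimes M'$ is killed by $T_i+T_i'$ for $i\ge2$, and by $g(T_1+T_1')$ for all $g\in\Sym^{m+1}\Lambda$. Then the vectors $g(T_1+T_1')\psi$, $g\in\Sym^m\Lambda$, span a space of dimension at most $\theta m$.
\end{Lemma}

\begin{proof}
We apply Lemma \ref{relations}(1) twice to $M\oplus M'$. With $L=\lfloor m/12\nu\rfloor$ we get a form $P_0$, of degree bounded in terms of $c$ and $\nu$, such that $P_0(T_1)\fm^{\lceil m/2\rceil}$ acts as zero. Choose $\epsilon>0$ so small that $8\nu\epsilon<1/4$ and $8\nu\epsilon\deg P_0<\theta/2$. From now on $L=\lfloor\epsilon m\rfloor$, and $P$ is the form given by the lemma for this $L$. Below, ``bounded'' means bounded in terms of $c$, $\theta$ and $\nu$. In particular, $\deg P$ is bounded. Put $\Sigma=T_1+T_1'$.

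Let ${\mathfrak j}$ be the ideal generated by $\fb_P$, $\fb_P'$ and the $T_i+T_i'$, $i\ge2$. Consider a zero of ${\mathfrak j}$, viewing $T_i$ and $T_i'$ as vectors in $\Lambda^*$. If $T_1\ne0$, then $T_i$ is proportional to $T_1$, since the line $T_i+\tau T_1$ lies in $\{P=0\}$. The same holds for $T_i'$. If also $P(\Sigma)\ne0$, then $T_1$ and $T_1'$ are not proportional, so $T_i=T_i'=0$ for $i\ge2$.

Next, let ${\mathfrak q}$ be the product of the ideals $(T_1(\lambda),T_1'(\lambda'))$ over the pairs of non-proportional linear factors $\lambda,\lambda'$ of $P$. Then ${\mathfrak q}P(\Sigma)$ vanishes on $\{P(T_1)=P(T_1')=0\}$. By the effective Nullstellensatz \cite{Ko} there is a bounded $b$ such that, for $i\ge2$,
\begin{equation}\label{null}
\big((T_i,T_i')\,\fm\fm'P(\Sigma)\big)^b\subset{\mathfrak j},\qquad({\mathfrak q}P(\Sigma))^b\subset(P(T_1),P(T_1')).
\end{equation}
Modulo $\Sigma$ each factor of ${\mathfrak q}$ equals $\fm+\fm'$. So ${\mathfrak q}^b+(\Sigma)\supset(\fm+\fm')^{b'}$ for a bounded $b'$.

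Now let $g=P^bg_1\in\Sym^m\Lambda$, where $g_1$ is divisible by $P_0^{8\nu L}$. Such $g$ form a subspace of codimension at most $\theta m/2+b\deg P$. So it suffices to show that $u=g(\Sigma)\psi$ lies in a fixed space of bounded dimension.

Expand $g_1(\Sigma)$ into bihomogeneous parts. A part of degree less than $8\nu L$ in $T_1'$ is a multiple of $P_0(T_1)$ by a polynomial of degree at least $m/2$ in $T_1$. So it acts as zero. The same holds with $T_1$ and $T_1'$ exchanged. Hence
$$g_1(\Sigma)\psi\in(\fm\fm')^{8\nu L}\psi .$$
The space $(\fm\fm')^{6\nu L}\psi$ is killed by ${\mathfrak j}$. Choose $z\in\Lambda$ not dividing $P$, and use the notation of Lemma \ref{relations}(2). By (\ref{null}), the $\kappa[T_1,T_1']$-module $(\fm\fm')^{6\nu L+b}P(\Sigma)^b\psi$ lies in $M^{(b)}\otimes M'^{(b)}$. It is killed by $P(T_1)$ and $P(T_1')$, and $\fm^{L+\deg P}\subset(t_1^L,P(T_1))$. Therefore
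$$u\in t_1^LM^{(b)}\otimes t_1'^LM'^{(b)} .$$
Moreover, $u$ is killed by $\Sigma$, and by ${\mathfrak q}^b$ because of (\ref{null}). So it is killed by $t_1^{b'}$ and $t_1'^{b'}$. Finally, $t_1^LM^{(b)}\cap\ker t_1^{b'}$ has bounded dimension by Lemma \ref{relations}(2), and the same holds for $M'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wild}]
If $p=0$ we work over $K$ and put $b=a$. If $p>0$ we work over $\bar K$ and put $b=\min\{a,p-1\}$. In that case all kernel bundles below are to be pulled back by $\mathrm{Fr}^s$, with $s$ as in Lemma \ref{derivative}. Since $S_{a-b}\otimes\cK_b\to\cK_a$ is surjective, that lemma gives a non-zero map $F\otimes\pi^*\cK_b\to Q$. Passing to subquotients of the same slopes, we may assume that $F$ and $Q$ are Gieseker semistable.

\medskip
\emph{Step 1.} We degenerate $F$ and $Q$ to equivariant sheaves on a cone.

Embed $X$ by $H$ and choose general coordinates $x_1,\dots,x_\nu,y_0,y_1,\dots$, so that $\pi$ is given by $x_1,\dots,x_\nu,y_0,y_1,y_2$. Then $C=D\cap\{x=0\}$ is a smooth curve lying over the generic plane curve $\bar C=\bar D\cap\{x=0\}$. Let $D_0$ be the cone over $C$ with vertex $\{y=0\}$, and let $D^\circ$ be the complement of the vertex. The vertex has codimension $2$ in $D_0$, and $D^\circ$ is a vector bundle over $C$.

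Let $B$ be the group generated by the scalings of the $x_i$ and by the substitutions
$$x_i\mapsto x_i+z\quad(z\in\langle y_0,y_1,y_2\rangle),\qquad x_1\mapsto x_1+\tau x_i\quad(i\ge2).$$
It is split solvable, it preserves $D_0$, and $\pi^*\cK_b$ is $B$-equivariant. Its unipotent radical $U$ acts transitively on the fibres of $D^\circ\to C$.

Move $F$ and $Q$ by a subgroup ${\mathbb G}_m$ or ${\mathbb G}_a$ of $B$. By Langton's theorem \cite[Theorem 2.B.1]{HL} they have Gieseker semistable limits over the same field. After rescaling, the map $F\otimes\pi^*\cK_b\to Q$ has a non-zero limit. We first scale all $x_i$ simultaneously, so that $D$ tends to a scheme which coincides with $D_0$ away from the vertex. The limits are pure, so they are torsion free sheaves on $D_0$, with the same ranks and slopes as before.

Now write $B=B_1B_2\cdots$ as a product of one-parameter subgroups such that each $B_1\cdots B_j$ is normal, and take the limits along $B_1,B_2,\dots$ in turn. As in the proof of Borel's fixed point theorem, we reach sheaves whose points in the moduli scheme of semistable sheaves (see \cite{HL} and \cite{La1}) are fixed by $B$. We replace them by suitable factors of their socle filtrations if $p=0$, and of their Jordan--H\"older filtrations if $p>0$. Then $F$ and $Q$ are geometrically polystable, and stable if $p>0$. As $B$ is connected, their isomorphism classes are $B$-invariant.

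The pairs consisting of $\beta\in B$ and an isomorphism $\beta^*F\simeq F$ form an extension of $B$ by the connected reductive group $\operatorname{Aut}F$. The radical of this group is an extension of $B$ by a group of multiplicative type. So it contains a copy of $U$, normalized by a split torus isogenous to the diagonal torus of $B$. Thus $U$ and such a torus act on $F$, and likewise on $Q$. In particular, $F$ and $Q$ are locally free on $D^\circ$. Since $U$ is unipotent, there is a non-zero $U$-invariant map
$$\phi:\pi^*\cK_b\to W={\mathcal Hom}(F,Q)\qquad\text{on }D^\circ.$$

By Theorem \ref{tensor}, applied on the normalization of $D_0$, all non-zero subsheaves of $W$ have negative degree. Let $\cK_b'$ be the kernel bundle of the plane with coordinates $y_0,y_1,y_2$. On $D^\circ$ its pull-back is a subbundle of $\pi^*\cK_b$ with trivial quotient. So $\phi$ is non-zero on this subbundle. By $U$-invariance, its image is isomorphic to the pull-back of the image $I$ of $\pi^*\cK'_b|_C\to W|_C$. Therefore
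\begin{equation}\label{negative}
I\ne0\qquad\text{and}\qquad\mu_{\max}(I)<0 .
\end{equation}

Let $\eta$ be a geometric generic point of $C$. Let $\Lambda\subset\langle y_0,y_1,y_2\rangle$ be the space of forms vanishing at $\pi(\eta)$. Put $M=Q(\eta)$ and $M'=F(\eta)^*$, so that $\dim M+\dim M'\le r$. The point $\eta$ is fixed by the torus and by the above substitutions with $z\in\Lambda$. So they act on $M$ and $M'$. The torus gives gradings by ${\mathbb Q}^\nu$, which we turn into gradings by $\ZZ^\nu$ by shifting each coset.

\medskip
\emph{Step 2.} We prove (1).

Since $b!$ is invertible, taking polars identifies the quotient of $\cK_b'$ by the subbundle with fibres $\Sym^b\Lambda$ with $\cK'_{b-1}(1)$. This bundle is globally generated. So by (\ref{negative}) the map $\phi(\eta)$ does not vanish on $\Sym^b\Lambda$. Hence $\phi(z^b)\ne0$ for some $z\in\Lambda$.

Let $u_i$ be the substitution $x_i\mapsto x_i+z$. As $(u_1-1)^bx_1^b=b!\,z^b$, the operator $(u_1-1)^b$ is non-zero on $M\otimes M'$. Let $j$ and $j'$ be the largest exponents for which the power of $u_1-1$ is non-zero on $M$ and on $M'$, respectively. Then $j+j'\ge b$, and so $r\ge b+2$. If $p\ge r$, this excludes $b=p-1$. Thus $b=a$, and we may assume that $j\ge a/2$.

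As $p=0$ or $p>\dim M$, the logarithm is defined and additive on commuting unipotent operators on $M$. Put $t_i=\log u_i$. Conjugating by $x_1\mapsto x_1\pm x_i$, we see that the ideal of polynomial relations among the $t_i$ is stable under $t_i\mapsto t_i+t_1$ for $i\ge2$. If it contained a monomial of degree $j$, then by taking finite differences it would contain $t_1^j$. So $t_1^{s_1}\cdots t_\nu^{s_\nu}\ne0$ whenever $\sum s_i=j$.

Each $t_i$ is a sum of homogeneous operators whose degrees are positive multiples of $e_i$, and all these operators commute. So some product of them, with $s_i$ factors in the direction $e_i$, is non-zero on a homogeneous vector. Partial products give $\prod(s_i+1)$ non-zero vectors of distinct degrees. Taking all $s_i\ge\lfloor j/\nu\rfloor$ proves (1).

\medskip
\emph{Step 3.} We prove (2).

Let $p=0$ and suppose that $r\le ca^\nu$. The derivations $z\,\partial/\partial x_i$ and $x_i\,\partial/\partial x_1$ make $M$ and $M'$ into modules in the above sense.

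Let $\bar I$ be the image of $\cK_a'|_{\bar C}\to\pi_*I$, and let $\rho$ be its rank. It is defined over $K$. Since pull-back to $C$ preserves semistability, $\bar I$ also satisfies (\ref{negative}). The fibre of $\cK_a'$ at $\pi(\eta)$ is $\bigoplus_{m=1}^ay_0^{a-m}\Sym^m\Lambda$. Let $\rho_m$ be the dimension of the image of the $m$-th summand in $\bar I$. We claim that for large $a$,
\begin{equation}\label{layers}
\rho_m\le a/20\qquad\text{for all }m.
\end{equation}
This is clear if $m+1\le a/20$. Otherwise we apply Lemma \ref{socle}, with $\theta=1/(20d)$, to $\psi=\phi(y_0^{a-m}x_1^m)$ at each of the $d$ points over $\pi(\eta)$. For $g\in\Sym^m\Lambda$ we have $g(T_1+T_1')\psi=m!\,\phi(y_0^{a-m}g)$, so (\ref{layers}) follows. In particular, $\rho\le a^2/20$.

Pushing out the sequence defining $\cK_a'$, we get a globally generated bundle $G$ and an exact sequence
$$0\to\bar I\to G\to\cO_{\bar C}(a)\to0 .$$
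We have $h^0(G)\ge a(a+3)/2$. Let the Harder--Narasimhan factors of $G$ have ranks $r_i$ and slopes $a\lambda_i$, where $\lambda_1>\lambda_2>\dots\ge0$. Since $\Pic\bar C=\ZZ\cdot\cO(1)$ and $\deg\bar I<0$, we have $\sum r_i\lambda_i\le a-1$. Write $\lambda_1=a-e$. By (\ref{h0}),
$$a(a+3)\le6(\rho+1)+(a-1)(a-e+3),\qquad\text{so}\qquad e(a-1)\le6\rho .$$
Hence $1\le e<a/2$ and $r_1=1$. The maximal destabilizing subbundle of $G$ is defined over $K$, so $e$ is an integer and this subbundle is $\cO_{\bar C}(a-e)$. It does not lie in $\bar I$, so it maps to $\cO_{\bar C}(a)$ by a non-zero form $g_0$ of degree $e$.

As $H^0(\bar I)=0$, the sections of $G$ given by the multiples of $g_0$ lie in $\cO_{\bar C}(a-e)$. Therefore $g_0\cK'_{a-e}$ maps to zero in $\bar I$. Since $g_0$ does not vanish at $\pi(\eta)$, its multiples of degree $a$ realize all jets of order $a-e$ at this point. So the fibre of $\bar I$ is spanned by the summands with $m>a-e$. By (\ref{layers}) we get $\rho\le ea/20$, which contradicts $e(a-1)\le6\rho$.
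\end{proof}

\section{Restriction theorem independent of the rank}

Theorem \ref{main} is the case $p=0$ of the second part of the following theorem.

\begin{Theorem}\label{final}
There are constants $c_n$ and $a_0(n,d)$ with the following property. Let $E$ be a semistable torsion free sheaf of rank $r$ on $X$ and let $a$ be a positive integer. The restriction of $E$ to a general divisor in $|aH|$ is semistable in each of the following cases.
\begin{enumerate}
\item $a\ge2n\,\hD(E)^{1/n}$, and $p=0$ or $p\ge r$ or $n=2$.
\item $a\ge a_0(n,d)$, $\hD(E)\le(2a-1)h(a)$, and $p=0$ or $r\ge c_na^{n-2}$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Suppose that the restriction is not semistable. Then neither is $E_D$.

(1) Assume first that $\hD/r\le a^2/4n$. Proposition \ref{extend} gives $e\le a/4n$ and $\hD\ge ar$. We have $(1-1/4n)^{n-1}\ge3/4$ and $(n+1)(n-1)!\le\frac38(4n)^{n-1}$. So Theorem \ref{tame} yields
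$$\hD\ge ar>\frac{3a^n}{8(n-1)!}\ge\left(\frac a{2n}\right)^n .$$
Now assume that $\hD/r>a^2/4n$. We have $r>(a/2n)^{n-2}$, trivially for $n=2$ and by Theorem \ref{wild}(1) for $n\ge3$. So again $\hD>(a/2n)^n$. In both cases we get a contradiction.

(2) Choose $\theta\in(0,1/5]$, depending only on $n$, such that
$$h(a-e+1)-(n+1)e^{n-1}\ge\tfrac34h(a)\qquad\text{for }1\le e\le\theta a .$$
Put $c_n=2n/\theta$. For large $a$ the inequality $r\ge c_na^{n-2}$ holds also when $p=0$. This follows from Theorem \ref{flenner} if $n=2$ and from Theorem \ref{wild}(2) if $n\ge3$.

Hence $\hD/r\le\theta a^2$, and $e\le\theta a$ by Proposition \ref{extend}. Theorem \ref{tame} gives $r>\frac34h(a)$, so $\hD/r<3a$. By Proposition \ref{exact} we have $r\ge h(a)$. But then $\hD\le(2a-1)r$, which contradicts Theorem \ref{perrank}.
\end{proof}

\begin{Example}\label{example}
Let $Y\subset\PP^n$ be a hyperplane and $a\ge1$. In any characteristic, consider the elementary transformation
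$$0\to E\to H^0(\cO_Y(a))\otimes\cO_{\PP^n}\to\cO_Y(a)\to0 .$$
Then $E$ is a vector bundle of rank $r=h(a)$ with $c_1(E)=-1$ and $\mathrm{ch}_2(E)=\frac12-a$. So
$$\hD(E)=\Delta(E)=(2a-1)h(a)+1 .$$
A subsheaf of degree $0$ of a trivial bundle has a trivial reflexive hull, and $H^0(E)=0$. So all non-zero subsheaves of $E$ have degree at most $-1$, and $E$ is stable.

Let $\{f=0\}$ be any hypersurface of degree $a$ not containing $Y$. The vector $f|_Y\in H^0(\cO_Y(a))$ defines a non-zero section of the restriction of $E$ to it. This restriction has negative degree, so it is not semistable. Thus the bounds in Theorems \ref{main} and \ref{perrank} cannot be improved, and neither can the exponent $1/n$ in Theorem \ref{final}(1).
\end{Example}

\begin{thebibliography}{IMP}

\bibitem[BK]{BK} V. Balaji, J. Koll\'ar, Restrictions of stable bundles, arXiv:1102.0263.

\bibitem[Bo]{Bo} F. A. Bogomolov, Stable vector bundles on projective surfaces, \emph{Mat. Sb.} {\bf185} (1994), 3--26.

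\bibitem[DS]{DS} R. Du, H. M. Sun, Asymptotic stability of higher-order kernel bundles on curves, arXiv:2612.24167.

\bibitem[Fe]{Fe} S. Feyzbakhsh, An effective restriction theorem via wall-crossing and Mercat's conjecture, arXiv:1608.07825.

\bibitem[FL]{FL} S. Feyzbakhsh, C. Li, Higher rank Clifford indices of curves on a K3 surface, \emph{Selecta Math.} {\bf27} (2021); arXiv:1810.10825.

\bibitem[Fl]{Fl} H. Flenner, Restrictions of semistable bundles on projective varieties, \emph{Comment. Math. Helv.} {\bf59} (1984), 635--650.

\bibitem[HL]{HL} D. Huybrechts, M. Lehn, \emph{The geometry of moduli spaces of sheaves}, Aspects of Mathematics E31, Vieweg, 1997.

\bibitem[IMP]{IMP} S. Ilangovan, V. B. Mehta, A. J. Parameswaran, Semistability and semisimplicity in representations of low height in positive characteristic, in: \emph{A tribute to C. S. Seshadri}, Birkh\"auser, 2003, 271--282.

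\bibitem[Ko]{Ko} J. Koll\'ar, Sharp effective Nullstellensatz, \emph{J. Amer. Math. Soc.} {\bf1} (1988), 963--975.

\bibitem[La1]{La1} A. Langer, Semistable sheaves in positive characteristic, \emph{Ann. of Math.} {\bf159} (2004), 251--276.

\bibitem[La2]{La2} A. Langer, A note on restriction theorems for semistable sheaves, \emph{Math. Res. Lett.} {\bf17} (2010), 823--832; arXiv:0905.4606.

\bibitem[La3]{La3} A. Langer, Bogomolov's inequality and Higgs sheaves on normal varieties in positive characteristic, arXiv:2210.08767.

\bibitem[Ma]{Ma} M. Maruyama, Boundedness of semistable sheaves of small ranks, \emph{Nagoya Math. J.} {\bf78} (1980), 65--94.

\end{thebibliography}

\end{document}
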